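\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ft}{\widehat}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Tiling, spectrality and aperiodicity of domains]{Tiling, spectrality and aperiodicity of domains: the critical dimension is three}
\author{Claude}
\date{Autonomous unpublished manuscript}

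\begin{abstract}
Call a bounded, connected, open subset of $\RR^d$ a domain. Greenfeld and Kolountzakis showed that the periodic tiling conjecture and both directions of Fuglede's conjecture fail for domains in high dimensions. They asked for the smallest such dimensions, and whether a stronger topological hypothesis would restore the conjectures. We show that each of the three statements holds for domains exactly when $d\le2$.

(a) A planar domain is spectral if and only if it tiles by translations, and then it tiles along a lattice. Nothing is assumed about its boundary.

(b) For every $d\ge3$, each of the three statements has a counterexample in $\RR^d$ which is a polycube homeomorphic to a closed ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{How much room does a connected counterexample need?}
Two well-known conjectures on translational tiles are true for convex bodies and false in general. Greenfeld and Kolountzakis \cite{GK} showed that connectedness does not save either of them: the components of a counterexample can be joined up by passing to a higher dimension. In this paper we find the exact dimension at which this becomes possible. Three dimensions leave enough room to turn a counterexample into a topological ball. In the plane, connected sets cannot pass around each other, and this alone forces both conjectures to hold.

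Throughout, a \emph{domain} is a non-empty, bounded, connected, open set. A \emph{polycube ball} is a finite union of closed cubes of a cubical grid which is homeomorphic to a closed ball. Its interior is a domain.

\subsection{Tilings and periodicity}
A set $\Omega\subset\RR^d$ \emph{tiles} with $A\subset\RR^d$ if almost every point lies in exactly one of the sets $\Omega+a$, $a\in A$. The tiling is \emph{periodic} if $A$ is invariant under a lattice of full rank. A tile with no periodic tiling is \emph{aperiodic}. The same terms apply to finite subsets of $\ZZ^d$.

\begin{conjecture}[Periodic tiling conjecture, see \cite{LW}]\label{ptc}
No translational tile of $\RR^d$ is aperiodic.
\end{conjecture}

This is known on the line \cite{LW} and for topological disks in the plane \cite{BN,Ke}. It is open for general planar sets; see \cite{DGGM}. Greenfeld and Tao \cite{GT} disproved it in large dimensions, and \cite{GK} made their tile connected using two more dimensions. A recent preprint of OpenAI \cite{OAI} gives an aperiodic tile in $\ZZ^3$. Kim \cite{Kim} showed how to make a tile connected within its own dimension when $d\ge3$. Demaine and Langerman \cite{DL} combined these constructions to prove that tiling by one connected polycube is undecidable. These results leave the topology of the tile otherwise uncontrolled, and Questions 1 and 2 of \cite{GK} ask whether Conjecture \ref{ptc} holds for simply connected sets, or at least for topological balls. It does not.

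\begin{theorem}\label{main:aperiodic}
For every $d\ge3$ there is a set $\Omega\subset\RR^d$ such that:
\begin{enumerate}
\item $\Omega$ is a polycube ball.
\item $\Omega$ tiles $\RR^d$ by translations.
\item No tiling by translates of $\Omega$ is periodic.
\end{enumerate}
Moreover, no algorithm decides whether a given polycube ball tiles $\RR^d$ by translations.
\end{theorem}

The proof converts any finite subset of $\ZZ^d$ into a polycube ball with the same tiling properties (Theorem \ref{thm:ball}). We apply this to the tiles of \cite{OAI} and \cite{DL}. For large $d$, the published example of \cite{GT} already gives (i)--(iii).

\subsection{Tiling and spectrality}
The set $\Omega$ is \emph{spectral} if $L^2(\Omega)$ has an orthogonal basis $\{e^{2\pi i\lambda\cdot x}\}_{\lambda\in\Lambda}$. Such a set $\Lambda$ is a \emph{spectrum}.

\begin{conjecture}[Fuglede \cite{Fu}]\label{fug}
A set is spectral if and only if it is a translational tile.
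\end{conjecture}

Fuglede showed that lattice tiles are spectral. His conjecture was proved for convex planar domains by Iosevich, Katz and Tao \cite{IKT}, and for all convex bodies by Lev and Matolcsi \cite{LM}. Tao \cite{Tao} found the first counterexample. Both directions fail for $d\ge3$ \cite{KM,FMM}, and by a recent preprint of Zhang \cite{Zh} they also fail for $d=2$. Connected counterexamples were obtained in \cite{GK}: spectral non-tiles for $d\ge5$, and non-spectral tiles in an unspecified dimension. We bring both dimensions down to three, with the simplest possible topology.

\begin{theorem}\label{main:balls}
For every $d\ge3$ there are polycube balls $\Omega_1,\Omega_2\subset\RR^d$ such that:
\begin{enumerate}
\item $\Omega_1$ is spectral and does not tile $\RR^d$ by translations.
\item $\Omega_2$ tiles $\RR^d$ by translations and is not spectral.
\end{enumerate}
\end{theorem}

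In view of \cite{Zh} one might expect to go down to the plane. Our main result says that this is impossible.

\begin{theorem}\label{main:plane}
For a domain $\Omega\subset\RR^2$ the following are equivalent:
\begin{enumerate}
\item $\Omega$ is spectral.
\item $\Omega$ tiles $\RR^2$ by translations.
\item $\Omega$ tiles $\RR^2$ with a lattice.
\end{enumerate}
\end{theorem}

This removes the convexity hypothesis from \cite{IKT}. To our knowledge (i)$\Rightarrow$(ii) is new even for polyominoes; the case of three unit squares was settled recently in \cite{CFKL}. The implication (ii)$\Rightarrow$(iii) extends \cite{BN,Ke} from disks to domains with arbitrary boundary. Since a domain in $\RR$ is an interval, we obtain a complete answer, for domains, to Questions 5--7 of \cite{GK}.

\begin{corollary}
Conjecture \ref{ptc}, and each direction of Conjecture \ref{fug}, holds for all domains in $\RR^d$ if and only if $d\le2$. The same is true with topological balls in place of domains.
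\end{corollary}

The proof of Theorem \ref{main:plane} starts from the weak tiling measure of \cite{LM}, which one may view as the distribution of the neighbours of a tile. In Section \ref{sec:measure} we establish further properties of this measure. In Section \ref{sec:plane} we arrange the neighbours in a circle around $\Omega$. If there were no lattice tiling, each of them would leave some spare room on the circle, and their total weight is too large to allow this. Section \ref{sec:balls} contains the constructions for $d\ge3$.

\subsection{Notation and preliminaries}
We write $|E|$ for Lebesgue measure or for cardinality, and $\delta_A=\sum_{a\in A}\delta_a$. The following facts about a bounded set $\Omega$ are standard; see \cite[Section 1.4]{GK} and \cite{GL}.
\begin{itemize}
\item A spectrum of $\Omega$ is uniformly discrete and has density $|\Omega|$. If $\Omega$ has an orthogonal set of frequencies of density $|\Omega|$, then $\Omega$ is spectral.
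\item $\Lambda$ is a spectrum if and only if $\sum_{\lambda\in\Lambda}|\ft{\one_\Omega}(\xi-\lambda)|^2=|\Omega|^2$ for all $\xi$.
\item If $E$ is bounded and $\Lambda$ is uniformly discrete, then
\begin{equation}\label{eq:tail}
\sup_\xi\sum_{\lambda\in\Lambda,\ |\lambda-\xi|>\rho}|\ft{\one_E}(\xi-\lambda)|^2\to0\qquad(\rho\to\infty).
\end{equation}
Indeed, $\ft{\one_E}=\ft{\one_E}*\varphi$ for a Schwartz function $\varphi$, so $|\ft{\one_E}|^2\le\|\varphi\|_1\,|\ft{\one_E}|^2*|\varphi|$.
\end{itemize}

A \emph{spectrum} of a finite set $F\subset\ZZ^d$ is a set $\Sigma\subset\RR^d$ with $|\Sigma|=|F|$ and $\ft{\delta_F}(\sigma-\sigma')=0$ for all distinct $\sigma,\sigma'\in\Sigma$. We use four known results.

\begin{proposition}\label{inputs}
Let $d\ge3$.
\begin{enumerate}
\item \cite{OAI} Some finite subset of $\ZZ^d$ is an aperiodic tile.
\item \cite[Theorem 1.1]{DL} It is undecidable whether a finite subset of $\ZZ^d$ tiles.
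\item \cite{KM} Some finite subset of $\ZZ^d$ has a spectrum in $\mathbb Q^d$ and does not tile.
\item \cite{FMM} Some finite subset of $\ZZ^d$ tiles and has no spectrum.
\end{enumerate}
\end{proposition}

The examples are given in $\ZZ^3$, and appending zero coordinates preserves their properties. The spectrum in (iii) is rational because the example is lifted from a finite group. Theorem \ref{main:plane} does not use Proposition \ref{inputs}.

\section{The neighbours of a tile or of a spectral set}\label{sec:measure}

\begin{theorem}[Properties of the neighbour measure]\label{thm:measure}
Let $\Omega\subset\RR^d$ be a bounded open set which tiles or is spectral. There is an even, positive, locally finite measure $\gamma$, with support $T$, such that:
\begin{enumerate}
\item $\gamma(\{0\})=1$, $T\cap(\Omega-\Omega)=\{0\}$, and $\gamma(y-\Omega)=1$ for almost every $y$.
\item For all $t\in T$ and $y\in\RR^d$ there is $r\in T\cap(T+t)$ with $y\in\overline\Omega+r$.
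\item $\gamma(Q)\le1$ for every Borel set $Q$ with $(Q-Q)\cap T\subset\{0\}$.
\item If $\gamma(\{r\})\ge1$ then $T+r=T$.
\end{enumerate}
\end{theorem}

For spectral sets, the measure and property (i) are due to Lev and Matolcsi \cite{LM}. Property (iii) is a continuous version of the clique inequalities for orthonormal representations of graphs \cite{GLS}. Property (ii) is in the spirit of the local consistency of operator solutions to constraint systems \cite{AKS}.

\begin{proof}
We first construct a unital $*$-algebra with a positive trace $\tr$, and positive elements $P(E)$ which depend additively on the bounded Borel set $E$, such that
\begin{gather}
P(y-\Omega)=1,\qquad P(E)P(E')=P(E\cap E')\quad\text{for }E,E'\subset y-\Omega,\label{eq:P1}\\
\tr P(E)=|E|,\qquad \tr\bigl(P(E)P(E')\bigr)=\int|E\cap(E'-t)|\,d\gamma(t).\label{eq:P2}
\end{gather}
A subscript $n$ on a set denotes its intersection with $[-n,n]^d$. According as $\Omega$ has a tiling set $A$ or a spectrum $\Lambda$, put
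\[
\gamma_n=\frac{|\Omega|}{(2n)^d}\sum_{a,a'\in A_n}\delta_{a-a'}
\qquad\text{or}\qquad
d\gamma_n=\frac1{|\Omega||\Lambda_n|}\Bigl|\sum_{\lambda\in\Lambda_n}e^{2\pi i\lambda\cdot x}\Bigr|^2dx.
\]
These measures are even and uniformly translation-bounded. Let $\gamma$ be their vague limit along a subsequence, and let $\mathrm{LIM}$ be a generalized limit along this subsequence.

For a tiling, use the algebra $L^\infty(\RR^d)$. Let $P(E)$ be the function $x\mapsto|A\cap(x+E)|$, and let $\tr$ be $|\Omega|$ times the $\mathrm{LIM}$ of the means over $[-n,n]^d$. Then \eqref{eq:P1} and \eqref{eq:P2} are immediate.

For a spectrum, let $P(E)$ be the operator on $\ell^2(\Lambda)$ with matrix $|\Omega|^{-1}\ft{\one_E}(\lambda-\mu)$. The set $\Lambda$ is a spectrum of every $y-\Omega$. So for $E\subset y-\Omega$ this is the matrix of multiplication by $\one_E$ on $L^2(y-\Omega)$, which gives \eqref{eq:P1}. Every $P(E)$ is a finite sum of such projections. On the algebra they generate, put
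\[
\tr B=|\Omega|\,\mathrm{LIM}\,|\Lambda_n|^{-1}\operatorname{Tr}(\Pi_nB\Pi_n),
\]
where $\Pi_n$ is the projection onto $\ell^2(\Lambda_n)$. By \eqref{eq:tail}, the commutator of $\Pi_n$ and $P(E)$ has Hilbert--Schmidt norm $o(|\Lambda_n|^{1/2})$. Hence $\tr$ is a trace, and $\tr(P(E)P(E'))$ may be computed with both indices restricted to $\Lambda_n$. Expanding the matrix entries gives \eqref{eq:P2}.

In both cases we factor out the ideal $\{B:\tr B^*B=0\}$, on which $\tr$ vanishes. Two projections $P,P'$ with $\tr(PP')=0$ then satisfy $PP'=0$. By \eqref{eq:P2} and additivity,
\begin{equation}\label{eq:P3}
P(E)P(E')=0\quad\text{if }E\cap E'=\emptyset\text{ and }(E'-E)\cap T\subset\{0\}.
\end{equation}

(i) For $E,E'\subset-\Omega$ the integral in \eqref{eq:P2} equals $|E\cap E'|$. Taking small balls shows that $\gamma=\delta_0$ on $\Omega-\Omega$. Taking $E'=-\Omega$ and arbitrary $E$ gives $|E|=\int_E\gamma(-x-\Omega)\,dx$, which is the last assertion.

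(ii) Suppose not. By compactness there are $\varepsilon>0$ and a partition $y-\Omega=G\sqcup G'$ with $\dist(G,T)\ge\varepsilon$ and $\dist(G',T+t)\ge\varepsilon$. Let $B$ be the open $\varepsilon$-ball about $0$. By \eqref{eq:P1} and \eqref{eq:P3},
\[
P(B)P(B+t)=P(B)\bigl(P(G)+P(G')\bigr)P(B+t)=0.
\]
But the left side has positive trace, since $t\in T$.

(iii) We may assume that $Q$ is compact. As $0$ is isolated in $T$, the set $Q'=Q+B$ also satisfies $(Q'-Q')\cap T\subset\{0\}$ for a small ball $B$ about $0$. Cutting $Q'$ into small pieces and using \eqref{eq:P3}, we see that $P(Q')$ is a projection. Thus
\[
|B|\gamma(Q)\le\tr(P(B)P(Q'))\le\tr P(B)=|B|.
\]

(iv) For every small ball $B$ we have $\tr(P(B)P(B+r))\ge|B|$, so $\tr(P(B)-P(B+r))^2\le0$ and $P(B)=P(B+r)$. The claim follows from \eqref{eq:P2}.
\end{proof}

\begin{lemma}\label{lm:periodic}
If $\gamma$ comes from a spectrum $\Lambda$ and $T\subset\ZZ^d$, then $\Omega$ has a $\ZZ^d$-periodic spectrum.
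\end{lemma}

\begin{proof}
The measures $\ft{\gamma_n}=(|\Omega||\Lambda_n|)^{-1}\sum_{\lambda,\mu\in\Lambda_n}\delta_{\lambda-\mu}$ converge to $\ft\gamma$ along our subsequence. The limit is $\ZZ^d$-periodic and equals $\delta_0/|\Omega|$ near $0$. So for each $k\in\ZZ^d$ and $\varepsilon>0$, the proportion of $\lambda\in\Lambda_n$ with $\dist(\lambda+k,\Lambda)>\varepsilon$ tends to zero. As $\Lambda$ is uniformly discrete, for each $j$ there is therefore $\lambda_j\in\Lambda$ such that $\dist(\lambda\pm e_i,\Lambda)\le1/j$ for all $i$ and all $\lambda\in\Lambda$ with $|\lambda-\lambda_j|\le j$. A subsequence of the sets $\Lambda-\lambda_j$ converges locally to a $\ZZ^d$-periodic set. This set is a spectrum, because \eqref{eq:tail} lets us pass to the limit in $\sum_\lambda|\ft{\one_\Omega}(\xi-\lambda)|^2=|\Omega|^2$.
\end{proof}

\section{Counterexamples that are topological balls}\label{sec:balls}

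\begin{theorem}[Turning a finite set into a ball]\label{thm:ball}
Let $d\ge3$ and let $F\subset\ZZ^d$ be finite, with $n=|F|\ge2$. One can effectively construct a polycube ball $\Omega\subset\RR^d$ such that:
\begin{enumerate}
\item $\Omega$ tiles if and only if $F$ tiles, and $\Omega$ has a periodic tiling if and only if $F$ has one.
\item If $\Omega$ is spectral then $F$ has a spectrum.
\end{enumerate}
If $F$ has a spectrum in $\mathbb Q^d$, then $\Omega$ can be chosen to be spectral.
\end{theorem}

As in \cite{Kim}, we cut up a fundamental domain of the lattice and rearrange the pieces. If every piece is placed along $F$, then one contact between two pieces is repeated for each representation of a vector as a difference of points of $F$, and this tends to create loops. We avoid the repetitions by placing one piece along $F$ and the other along a dilate $pF$.

\subsection{The rod and stack construction}
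For a non-singular integer matrix $L$, the set $LF$ tiles each coset of $L\ZZ^d$ separately, and its spectra are the images of those of $F$ under $(L^\top)^{-1}$. So replacing $F$ by $LF$ changes none of the properties in question. We may thus assume that $F=\{f_1,\dots,f_n\}\subset4\ZZ^d$, and that the first and the last coordinate are each injective on $F$.

Fix a prime $p$ larger than $n$ and than the diameter of $F$. If a spectrum $\Sigma\subset N^{-1}\ZZ^d$ is given, take $p\equiv1\pmod N$. Call the last coordinate the \emph{height}, and let $\pi$ delete it. By the choice of $p$, the $n^2$ points
\[
v_{ij}=\pi(pf_j-f_i)\in4\ZZ^{d-1}
\]
are distinct. Put $U=[0,\frac14]^{d-1}$.

We use repeatedly that two piecewise linear $d$-balls which meet exactly in a $(d-1)$-ball of their boundaries form a ball, and that removing from a ball a box which meets its boundary in one facet leaves a ball \cite[Chapter 3]{RS}.

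\smallskip\noindent\emph{The rod.}
Let $H$ be an integer exceeding the absolute values of the heights of all $pf_j-f_i$. Divide $[0,\frac14]$ into consecutive equal intervals $I_{-H},\dots,I_H$, and put
\[
R=\bigcup_{|k|\le H}I_k\times[0,\tfrac14]^{d-2}\times[h_k,h_k+1],\qquad h_k=k-\frac k{8H}.
\]
Consecutive boxes meet in a $(d-1)$-dimensional box and the others are disjoint, so $R$ is a ball. Its $\ZZ^d$-translates tile the columns $(U+\ZZ^{d-1})\times\RR$. At heights in $k+[\frac14,\frac34]$ the rod coincides with its $k$-th box.

\smallskip\noindent\emph{The stack.}
Consider the graph whose vertices are the points of $\frac12\ZZ^{d-1}$ with at most one non-integer coordinate, with edges between vertices at distance $\frac12$. For a vertex $a$, let $D_a$ be the closure of $(a+[0,1]^{d-1})\setminus(U+\ZZ^{d-1})$. Exactly one translate of $U$ is removed. It sits at a corner or on an edge of the cube, since $d-1\ge2$, so $D_a$ is a $(d-1)$-ball. For adjacent vertices, $D_a\cap D_{a'}$ is a half-cube, possibly with a corner box removed, and so is also a ball.

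For $v\in4\ZZ^{d-1}$, the set $D_a$ can meet $U+v$ only if $a\in v+[-1,0]^{d-1}$. The vertices having a coordinate congruent to $2$ modulo $4$ avoid all these cubes and form a connected subgraph. Choose a closed walk in this subgraph which starts at $(2,\dots,2)$ and passes through $v-2e_2$ for each of the $2n-1$ points
\begin{equation}\label{eq:chosen}
v=v_{ii}\quad(1\le i\le n),\qquad v=v_{i,i+1}\quad(1\le i<n).
\end{equation}
For each of these $v$, insert one detour from $v-2e_2$ straight to $v-e_2$ and back. Call the resulting walk $a_0,\dots,a_m=a_0$. Choose rational numbers $0=z_0<z_1=\frac14<\dots<z_m=\frac34<z_{m+1}=1$ and put
\[
S_0=\bigcup_{l=0}^mD_{a_l}\times[z_l,z_{l+1}].
\]
This is a ball, and its $\ZZ^d$-translates tile the complement of the columns. Its first and last layers lie in the unit cube $B=[2,3]^{d-1}\times[0,1]$.

\smallskip\noindent\emph{Pins and dents.}
We finish with the usual device for forcing alignment; compare \cite{GT,Kim}. Choose a fine grid of mesh $5w=1/M$, with $M$ an integer, such that $S_0$ and $R$ are unions of grid cubes. For each $u\in\{\pm e_1,\dots,\pm e_d\}$ choose a grid cube $B_u$ on the facet of $B$ with outer normal $u$, and let $B_u'=B_u-(1-5w)u$ be the cube opposite to it. We require these $4d$ cubes to be disjoint, to lie in the first or last layer, and to meet the boundary of their layer only in their outer facet.

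Let $K_u\subset B_u$ be the box centred on the outer facet, of length $2w$ in the direction $u$ and of width $w$ in the other directions. Remove each $K_u$, leaving a \emph{dent}, and attach the \emph{pin} $K_u-u$, which protrudes from $B_u'$. Call the resulting closed ball $S$. We have only moved material by lattice vectors, so $S\cup R$ tiles with $\ZZ^d$, and $|S|=1-4^{1-d}>\frac12$. Finally, set
\[
\Omega=(F+S)\cup(pF+R).
\]

\begin{lemma}\label{lm:ball}
$\Omega$ is a polycube ball, and $\one_\Omega=\one_S*\delta_F+\one_R*\delta_{pF}$ almost everywhere.
\end{lemma}

\begin{proof}
The stacks $S+f_i$ are disjoint, since their heights differ by at least $4$. The rods $R+pf_j$ are disjoint, since their first coordinates do. The rod $R+pf_j-f_i$ lies over $U+v_{ij}$, away from the pins. It misses $S$ unless $v=v_{ij}$ is one of the points \eqref{eq:chosen}. In that case it meets just one layer, the one over $D_{v-e_2}$. That layer has its heights in $[\frac14,\frac34]$, where the rod is a single box, and the two meet in a $(d-1)$-dimensional box in the hyperplane $x_2=v\cdot e_2$. Hence
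\[
R+pf_1,\quad S+f_1,\quad R+pf_2,\quad\dots,\quad R+pf_n,\quad S+f_n
\]
is a chain of balls in which consecutive members meet in a $(d-1)$-ball of their boundaries and all others are disjoint.
\end{proof}

\begin{lemma}\label{lm:rigid}
Let $\nu$ be a positive measure with $\nu(\{0\})=1$ and $\one_\Omega*\nu=1$ almost everywhere. Then $\nu*\delta_F=\delta_{\ZZ^d}$. In particular, $\supp\nu\subset\ZZ^d$.
\end{lemma}

\begin{proof}
Put $\mu=\nu*\delta_F$ and $\mu'=\nu*\delta_{pF}$, so that $\one_S*\mu+\one_R*\mu'=1$ almost everywhere. Suppose that $\mu(\{k\})\ge1$, as is the case for $k\in F$. Then no other translate of $S$ or $R$ used by $\mu$ or $\mu'$ overlaps $S+k$ in positive measure.

Take a point $y$ at which the identity holds, in the interior of the dent $K_u+k$ and within $\varepsilon<w$ of its floor. Consider a translate which contains $y$ and does not overlap $S+k$. Apart from the pins, $S$ and $R$ are unions of cubes of side $2w$. Such a cube cannot contain $y$ without overlapping the walls of the dent, and neither can a pin perpendicular to $u$. So $y$ lies in a pin parallel to $u$. This pin must be aligned with the dent and must end within $\varepsilon$ of the floor. That end is its free end, for otherwise the grid cube carrying the pin would overlap $S+k$. The translate is therefore $S+t$ with $t\in k+u+[0,\varepsilon]u$, and this segment has $\mu$-measure at least $1$. Letting $\varepsilon\to0$ gives $\mu(\{k+u\})\ge1$.

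By induction $\mu\ge\delta_{\ZZ^d}$. Since $S$ occupies more than half of the torus $\RR^d/\ZZ^d$, every translate of $S$ overlaps $S+\ZZ^d$ in positive measure. So $\mu$ has no further mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
(i) If $\Omega$ tiles with a set $A\ni0$, then $F$ tiles $\ZZ^d$ with $A$, by Lemma \ref{lm:rigid}. Conversely, let $F$ tile $\ZZ^d$ with $A$. Then so does $pF$, by the dilation lemma of Tijdeman and Szegedy \cite{Ti,Sz}. We recall its proof. The function $g=\delta_{pF}*\delta_A$ is congruent modulo $p$ to $\delta_F^{*p}*\delta_A=n^{p-1}$, so $g\ge1$. As $g*\delta_F=n$, we get $g=1$. It follows that $\one_\Omega*\delta_A=\one_{S\cup R}*\delta_{\ZZ^d}=1$. Thus, up to translation, $\Omega$ and $F$ have the same tiling sets.

(ii) Apply Theorem \ref{thm:measure} to the interior of $\Omega$. By Lemma \ref{lm:rigid}, $T\subset\ZZ^d$. By Lemma \ref{lm:periodic}, $\Omega$ has a spectrum $\Sigma'+\ZZ^d$, with $\Sigma'$ consisting of $|\Omega|=n$ points distinct modulo $\ZZ^d$. Let $\xi$ be a difference of two of these points. Then $\ft{\one_\Omega}$ vanishes on $\xi+\ZZ^d$, so the $\ZZ^d$-periodization of $\one_\Omega(x)e^{-2\pi i\xi\cdot x}$ is zero. On $S$ this periodization equals $e^{-2\pi i\xi\cdot x}\ft{\delta_F}(\xi)$. Hence $\Sigma'$ is a spectrum of $F$.

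Finally, let $\Sigma\subset N^{-1}\ZZ^d$ be the given spectrum. As $p\equiv1\pmod N$, we have $\ft{\one_\Omega}=\ft{\delta_F}\,\ft{\one_{S\cup R}}$ on $N^{-1}\ZZ^d$. The first factor vanishes on $\sigma-\sigma'+\ZZ^d$ for distinct $\sigma,\sigma'\in\Sigma$, and the second vanishes on $\ZZ^d\setminus\{0\}$. So $\Sigma+\ZZ^d$ is an orthogonal set of frequencies of density $n=|\Omega|$, and $\Omega$ is spectral.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main:aperiodic} and \ref{main:balls}]
Apply Theorem \ref{thm:ball} to the four parts of Proposition \ref{inputs}.
\end{proof}

\section{Planar domains that tile or are spectral}\label{sec:plane}

Let $\Omega\subset\RR^2$ be a domain which tiles or is spectral, and let $\gamma$ and $T$ be given by Theorem \ref{thm:measure}. Our goal is to show that $\Omega$ tiles with a lattice. We assume $0\in\Omega$ and write $X=\overline\Omega$.

Call a vector $t$ \emph{free} if $\Omega\cap(\Omega+t)=\emptyset$, which is equivalent to $X\cap(\Omega+t)=\emptyset$. Call it \emph{touching} if $X\cap(X+t)\ne\emptyset$. Every non-zero element of $T$ is free. Consequently $\gamma(y-\Omega)=0$ for $y\in\partial\Omega$, and so $|\partial\Omega|=0$.

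\subsection{Three neighbours in a line}
We first treat a degenerate configuration which an irregular boundary makes possible. The tool is the standard \emph{crossing principle}: a path and a continuum must meet if one of them has points strictly above and strictly below all of the other, while the other has points strictly to the left and to the right of all of the first. Part (ii) below is a form of Hopf's chord theorem \cite{Ho}.

\begin{lemma}\label{lm:cross}
Let $r$ and $s$ be free.
\begin{enumerate}
\item If $r,s$ are linearly independent and $r+s$ is touching, then $s-r$ is free.
\item If $r,s$ have the same direction, then $r+s$ is free.
\item Suppose that $r,s$ point horizontally to the right, $|r|<|s|$, and $r+s$ is touching. Then there is $x\in X$, leftmost in $X$ on its horizontal line, with $x+2r\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose affine coordinates in which the parallelogram $-r,0,s,s-r$ has a horizontal diagonal $[-r,s]$ and a vertical diagonal $[0,s-r]$. If $\Omega\cup(\Omega+s-r)$ were connected, a path in it would cross the continuum $(X-r)\cup(X+s)$. But these two sets are disjoint.

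(ii) Take $r,s$ horizontal. If $\Omega\cup(\Omega+r+s)$ were connected, it would contain a path from the left of $X+r$ to its right. The set $X+r$ has points strictly above and below this path, yet is disjoint from it.

(iii) Let $K=X\cup(X+r+s)$, a continuum disjoint from $\Omega+r$. One of the two horizontal supporting lines $\ell$ of $X$ satisfies $(X+r)\cap\ell\subset K$. Otherwise, adding to $\Omega+r$ two small disks about a top point and a bottom point of $X+r$, we could pass from below $K$ to above $K$, against the crossing principle. Let $x$ be the leftmost point of $X\cap\ell$. The point $x+r$ lies in $K$ and to the left of $x+r+s$, so $x+r\in X$. The same argument now gives $x+2r\in X$.
\end{proof}

\begin{proposition}\label{prop:line}
If two non-zero elements of $T$ have the same direction and their sum is touching, then $\Omega$ tiles with a lattice.
\end{proposition}

\begin{proof}
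Let the direction be horizontal and rightward. Call a rightward vector $r\in T$ \emph{short} if $2r$ is touching. By Lemma \ref{lm:cross}(iii), whenever two rightward elements of $T$ have a touching sum, the smaller one is short. The short vectors thus form a non-empty closed set; let $r$ be the smallest.

There is a point $z\in(X-r)\cap(X+r)$ which lies in no $X+s$ with $s\in T$ rightward and $s\ne r$. Indeed, $z\in X+s$ makes $r+s$ touching, so $|s|<|r|$ is excluded by minimality. If no larger $s$ has $r+s$ touching, any $z$ will do. Otherwise take $z=x+r$, with $x$ from Lemma \ref{lm:cross}(iii).

Choose $y_j\in\Omega+r$ with $y_j\to z$ and $\gamma(y_j-\Omega)=1$. By Fatou's lemma, the set of $s\in T$ for which $\Omega+s$ contains infinitely many $y_j$ has measure at least $1$. For such $s$ we have $s\ne0$ and $z\in X+s$, and $s-r$ is not free. By Lemma \ref{lm:cross}(i) and (ii), $s$ is horizontal and rightward, so $s=r$. Hence $\gamma(\{r\})\ge1$ and $T+r=T$.

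Next, $T\cap\RR r=\ZZ r$. Otherwise $T$ would contain a vector $s$ strictly between $0$ and $r$, as well as $2r-s$, and $s$ would be short. Since $T$ is closed and $r$-periodic, and $0$ is isolated in it, there is a smallest positive height $h$ of an element $s\in T$. By Theorem \ref{thm:measure}(iii), every translate of $[0,|r|)\times[0,h)$ has $\gamma$-measure at most $1$. By Theorem \ref{thm:measure}(i), $\gamma$ has mean density $1/|\Omega|$. Therefore $|r|h\le|\Omega|$.

It remains to see that all non-zero vectors $ks+jr$ with $k\ge0$ are free, since a lattice packing of determinant at most $|\Omega|$ is a tiling. For $k\le1$ they belong to $T$. Let $k\ge2$. If $\Omega\cup(\Omega+ks+jr)$ were connected, a path in it would cross the continuum $\bigcup_{|i|\le I}(X+s+2ir)$ for large $I$. By induction on $k$, these sets are disjoint.
\end{proof}

From now on we assume that the hypothesis of Proposition \ref{prop:line} fails. Let $C$ be the compact, symmetric set of touching vectors in $T\setminus\{0\}$, and put $Z_t=X\cup(X+t)$.

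\begin{lemma}\label{lm:holes}
The set $X$ and the sets $Z_t$, $t\in C$, have connected complements.
\end{lemma}

\begin{proof}
Let $t\in C\cup\{0\}$ and let $E$ be a bounded component of the complement of $Z_t$. By Theorem \ref{thm:measure}(ii), there is $r\in T\cap(T+t)$ such that $\Omega+r$ meets $E$. Then $r\ne0,t$, so $\Omega+r$ misses $Z_t$ and lies in $E$. Thus $\conv X+r\subset\conv X+[0,t]$, which forces $r\in[0,t]$. This is impossible for $t=0$. For $t\in C$, the vectors $r$ and $t-r$ satisfy the hypothesis of Proposition \ref{prop:line}.
\end{proof}

\subsection{Triads}
If $y$ lies in the unbounded component of the complement of a continuum $K$, then $x\mapsto\arg(x-y)$ has a continuous branch on a neighbourhood of $K$. Let $\Theta_K(p,q;y)$ be its increment from $p$ to $q$. This depends continuously on $p,q,y$. Similarly, $\Theta_\Gamma(y)$ denotes the increment along a path $\Gamma$ which misses $y$. For $v-u\in C$ and $y\notin(X+u)\cup(X+v)$, Lemma \ref{lm:holes} allows us to define
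\[
\omega(u,v;y)=\Theta_{(X+u)\cup(X+v)}(u,v;y).
\]

\begin{lemma}\label{lm:angle}
Let $t\in C$ and $s\notin\RR t$, with $s$ and $s-t$ free. For every $x\in\Omega$, the number $\Theta_{Z_t}(x,x+t;x+s)$ is the signed angle at $s$ of the triangle $0,t,s$.
\end{lemma}

\begin{proof}
This number is continuous in $x$ and congruent to the angle modulo $2\pi$, so it is constant. For a suitable $x\in\Omega$, a line parallel to $t$ separates $x+s$ strictly from $Z_t$. For that $x$ the number lies in $(-\pi,\pi)$.
\end{proof}

Adapting a term of \cite{BN}, we call non-collinear points $0,t,s$ a \emph{triad} if $t,s,s-t\in C$. Off $X\cup(X+t)\cup(X+s)$, define
\[
W(y)=\frac1{2\pi}\bigl(\omega(0,t;y)+\omega(t,s;y)+\omega(s,0;y)\bigr).
\]
This function is integer-valued and locally constant, and it vanishes near infinity. The triad is \emph{tight} if $W$ vanishes identically. Informally, the three translates then enclose no gap.

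\begin{lemma}\label{lm:tight}
If the triads $0,t,s$ and $0,-t,-s$ are both tight, then $\Omega$ tiles with $L=\ZZ t+\ZZ s$.
\end{lemma}

\begin{proof}
The $L$-translates of the two triangles triangulate the plane. Fix $y\notin\partial\Omega+L$ and let $M=\{l\in L:y\in\Omega+l\}$. No two points of $M$ are adjacent. We sum $\omega(u,v;y)$ over the edges of positively oriented cycles which avoid $M$.

Around a triangle the sum is $0$, by tightness. Around the hexagon of neighbours of $l\in M$ it is $2\pi$. To see this, move the endpoints of each edge from $u,v$ to $u+x,v+x$, where $x=y-l\in\Omega$. The corrections cancel, and by Lemma \ref{lm:angle} we get the sum of the six angles at $l$. Around a large lattice parallelogram centred near $y$ the sum is also $2\pi$, since each term is then the ordinary angle subtended by the edge. The parallelogram is the union of $|M|$ hexagons and of triangles with no vertex in $M$. Hence $|M|=1$.
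\end{proof}

\subsection{The cyclic order of the neighbours}
Call $(t,s)$ a \emph{compatible pair} if $t,s,s-t\in T\setminus\{0\}$. Write $\bt=(t,\tau)$ and $\bs=(s,\sigma)$ for vectors together with a chosen value of their argument. For a compatible pair we always take $\tau<\sigma<\tau+2\pi$, when this is possible. Let $X_\delta$ be the closed $\delta$-neighbourhood of $X$.

\begin{lemma}\label{lm:escape}
There is $\delta>0$ with the following property. If $(t,s)$ is compatible and both $X+t$ and $X+s$ meet $X_\delta$, then $t,s$ have different directions. Moreover, there are disjoint polygonal paths $\Gamma_t,\Gamma_s$ from $t,s$ to infinity, each ending in a ray, such that:
\begin{enumerate}
\item $\Gamma_t$ misses $X_\delta\cup(X+s)$, and $\Gamma_s$ misses $X_\delta\cup(X+t)$.
\item Neither $(X+t)\cup\Gamma_t$ nor $(X+s)\cup\Gamma_s$ separates $0$ from infinity.
\item The arguments $\upsilon_t=\tau+\Theta_{\Gamma_t}(0)$ and $\upsilon_s=\sigma+\Theta_{\Gamma_s}(0)$ of the two rays satisfy $\upsilon_t<\upsilon_s<\upsilon_t+2\pi$.
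\end{enumerate}
\end{lemma}

\begin{proof}
The compatible pairs for which both translates meet $X_\eta$ form a compact set. For $\eta=0$ none of them has equal directions, by our standing assumption. So the same holds for some $\eta>0$.

For such a pair, $t$ is a vertex of $\conv\{0,t,s\}$, so there is a unit vector $u_t$ with $u_t\cdot t>\max(0,u_t\cdot s)$. Choose $e\in\Omega$ such that $u_t\cdot(e+t)$ exceeds the maximum of $u_t\cdot x$ on $X\cup(X+s)$. Let $\Gamma_t$ go from $t$ to $e+t$ inside $\Omega+t$ and then follow the ray in the direction $u_t$. Define $\Gamma_s$ symmetrically. The two rays are disjoint, because each point of either ray is closer to its own starting point than to the other one. Thus the paths are disjoint, and (i) holds with $X$ in place of $X_\delta$. Translates of the same paths serve all nearby pairs, so compactness gives a uniform $\delta\le\eta$. For (ii), travel from $0$ inside $\Omega$ to a point where $u_t\cdot x$ is nearly minimal, and leave in the direction $-u_t$.

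We turn to (iii). The vector $x'+t-x$ does not vanish for $(x,x')\in\Omega\times\Omega$. To compute the increment of its argument from $(0,0)$ to $(0,e)$, we may go first along the diagonal to $(e,e)$, and then return $x$ to $0$; the two routes are homotopic. On the diagonal the vector is $t$. Afterwards, and along the ray, it has positive inner product with $u_t$. So $\upsilon_t$ is the argument of $u_t$ within $\pi/2$ of $\tau$, and likewise for $\upsilon_s$. Now consider all configurations $(\bt,\bs,u_t,u_s)$ with $t,s\neq0$ and $\tau<\sigma<\tau+2\pi$ which satisfy the inequalities imposed on $u_t,u_s$. They form a connected set, on which $u_t\ne u_s$. For $s=-t$, $u_t=t/|t|$ and $u_s=-u_t$ we have $\upsilon_s-\upsilon_t=\pi$. Hence $0<\upsilon_s-\upsilon_t<2\pi$ throughout.
\end{proof}

Fix this $\delta$, and let $t\in C$. By Theorem \ref{thm:measure}(ii), applied to a point of $X_\delta\setminus Z_t$, the vector $t$ belongs to a pair as in Lemma \ref{lm:escape}. So $\arg(t-y)$ has a continuous branch $\beta_\bt(y)$ on $X_\delta$ with $\beta_\bt(0)=\tau$. It equals $\upsilon_t-\Theta_{\Gamma_t}(y)$ for any of the paths $\Gamma_t$ above. For $y\in X_\delta\setminus X$ with $y\notin\partial\Omega+t$, define
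\[
\theta^\pm_\bt(y)=
\begin{cases}
\beta_\bt(y)-\omega(0,t;y),&y\notin X+t,\\
\tau+\Theta_{X+t}(t,y;0)\pm\pi,&y\in\Omega+t.
\end{cases}
\]
These are values of $\arg(-y)$, and they increase by $2\pi$ when $\tau$ does. In each of the two cases they depend continuously on $(\bt,y)$. Also
\begin{equation}\label{eq:jump}
\theta^+_\bt(y)-\theta^-_\bt(y)=2\pi\,\one_{\Omega+t}(y).
\end{equation}
One should think of them as the argument of $-y$ in the plane cut along $X+t$. In the first case we omit the sign. The next lemma says that compatible neighbours occur around $X$ in the order of their directions.

\begin{lemma}\label{lm:order}
If $t,s\in C$ are compatible, then $\theta^+_\bt(y)\le\theta^-_\bs(y)$ wherever both sides are defined.
\end{lemma}

\begin{proof}
Take $\Gamma_t,\Gamma_s$ from Lemma \ref{lm:escape}. Off $Z_t\cup\Gamma_t$ put
\[
g_t(y)=\upsilon_t-\Theta_{\Gamma_t}(y)-\omega(0,t;y),
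\]
and define $g_s$ similarly. The function $g_t$ is a continuous branch of $\arg(-y)$ which agrees with $\theta_\bt$ on $X_\delta\setminus Z_t$. It tends to $\psi-\pi$ as $y$ goes to infinity in a direction $\psi\in(\upsilon_t,\upsilon_t+2\pi)$.

\emph{Case 1: $y$ lies in $\Omega+t$ or in $\Omega+s$.} The branch $g_s$ is continuous on $(\Omega+t)\cup\Gamma_t$ and tends to $\upsilon_t+\pi$ along $\Gamma_t$. So $g_s(t)=\tau+\pi$, and $\theta_\bs(y)=\theta^+_\bt(y)$ for $y\in\Omega+t$. In the same way $g_t(s)=\sigma-\pi$, and $\theta_\bt(y)=\theta_\bs^-(y)$ for $y\in\Omega+s$.

\emph{Case 2: $y\notin Z_t\cup Z_s$.} By Theorem \ref{thm:measure}(ii) there is $r$ with $(t,r)$ compatible and $y\in X+r$. Let $\Gamma_t',\Gamma_r$ be the paths of Lemma \ref{lm:escape} for this pair. Going through $\Omega+r$ and along $\Gamma_r$, we get a path $\ell_t$ from $y$ to infinity which misses $Z_t\cup\Gamma_t'$. Define $\Gamma_s'$ and $\ell_s$ in the same way.

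Since $X$ is a continuum with connected complement, there is a closed polygonal disk $X'\subset X_\delta$ which contains $X$ in its interior and misses $\ell_t\cup\ell_s$. Let $Y$ be the closure of its exterior. Choose a polygonal path $\alpha_t$ in $(\Omega+t)\cap Y$ from a point $a_t\in\partial X'$ to $t$, and let $c_t$ be $\alpha_t$ followed by $\Gamma_t$. Define $c_s$ similarly. The paths $c_t$ and $c_s$ are disjoint, though they need not be simple.

The universal cover $\widetilde Y$ of $Y$ is a half-plane, on which the argument lifts to a real function $\phi$. Lift $c_t$ to the path $\tilde c_t$ along which $\phi\to\upsilon_t$. For a point off $\tilde c_t$, let $N_t$ be the signed number of times that a path to it from the region $\phi\ll0$ crosses $\tilde c_t$ from right to left. This is well defined, because $\tilde c_t$ runs from the boundary to infinity. Define $\tilde c_s$ and $N_s$ similarly. We claim that
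\begin{equation}\label{eq:count}
\theta_\bs(y)-\theta_\bt(y)=2\pi\sum_{\tilde y}\bigl(N_t(\tilde y)-N_s(\tilde y)\bigr),
\end{equation}
the sum being over the lifts of $y$. Indeed, the function
\[
G_t(z)=\upsilon_t-\Theta_{c_t}(z)-\Theta_{X'}(0,a_t;z)
\]
is a continuous branch of $\arg(-z)$ off $X'\cup c_t$, and it drops by $2\pi$ across $c_t$ from right to left. It equals $\theta_\bt(y)$ at $y$, because $\ell_t$ misses $X'\cup(X+t)$. Hence $G_s-G_t$ and the right side of \eqref{eq:count}, viewed as functions of the point, are locally constant with the same jumps. They agree near infinity, and the claim follows.

Next, $N_t(\tilde y)\in\{0,1\}$. We can reach $\tilde y$ along the boundary of $\widetilde Y$ and then by a segment lying over $X_\delta$. This route avoids the lifts of both $\Gamma_t$ and $\Gamma_t'$, so $N_t(\tilde y)$ is unchanged if $\Gamma_t$ is replaced by $\Gamma_t'$. After this replacement, $N_t$ is constant on the lift of $\ell_t$ starting at $\tilde y$. At large distances from the origin $N_t$ takes only the values $0$ and $1$. The same argument gives $N_s(\tilde y)\in\{0,1\}$.

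Finally, suppose $N_s(\tilde y)=1$. Let $V$ be the component of $\widetilde Y\setminus\tilde c_s$ containing the region $\phi\ll0$. Then $\tilde y\notin V$, while $\tilde c_t\subset V$ since $\upsilon_t<\upsilon_s$. A path from $\tilde y$ to $\tilde c_s$, stopped when it first gets there, misses $V$ and hence misses $\tilde c_t$. Continuing along $\tilde c_s$ to infinity, we find $N_t(\tilde y)=1$. So every term of \eqref{eq:count} is non-negative.
\end{proof}

A \emph{window} for a compatible pair $t,s\in C$ is a connected open set $O\subset X_\delta\setminus X$ such that $\overline O$ meets $X$, $\overline O$ misses $(X+t)\cup(X+s)$, and $\theta_\bs>\theta_\bt$ on $O$. The difference $\theta_\bs-\theta_\bt$ is a constant multiple of $2\pi$ on $O$. By continuity, $O$ is also a window for all nearby compatible pairs in $C$.

\begin{lemma}\label{lm:window}
A compatible pair $t,s\in C$ has a window, unless $0,t,s$ is a tight triad.
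\end{lemma}

\begin{proof}
Put $Z=(X+t)\cup(X+s)$. Suppose that a path outside $Z$ meets $X$ for the first time at a point $q$. It determines a candidate $O$: take a small disk $D$ about $q$, and the component of $D\setminus X$ containing the last part of the path. We need a path for which $\theta_\bs>\theta_\bt$ on $O$.

First let $X+t$ and $X+s$ be disjoint. At a distant point $y_0$ in a direction between $\upsilon_t$ and $\upsilon_s$ we have $g_s-g_t=2\pi$. On the sphere, the closures of $(X+t)\cup\Gamma_t$ and $(X+s)\cup\Gamma_s$ meet only at infinity. Neither separates $y_0$ from $0$, by Lemma \ref{lm:escape}(ii). By Janiszewski's theorem \cite[Section 1.1]{Po}, their union does not either. Along a path from $y_0$ to $0$ which avoids the union, $g_s-g_t$ remains equal to $2\pi$ until the path meets $X$. This gives a window.

Now let $s-t\in C$. By our standing assumption, $0,t,s$ are not collinear, so they form a triad. The function $\beta_\bs-\beta_\bt-\omega(t,s;\cdot)$ is continuous, with values in $2\pi\ZZ$, on the connected set $(X\setminus Z)\cup D$. By Lemma \ref{lm:angle}, its value at $0$ is $0$ if $\sigma-\tau<\pi$, and $2\pi$ if $\sigma-\tau>\pi$. So on any candidate $O$,
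\[
\theta_\bs-\theta_\bt=
\begin{cases}2\pi W,&\sigma-\tau<\pi,\\ 2\pi(W+1),&\sigma-\tau>\pi.\end{cases}
\]
If $\sigma-\tau>\pi$, choose $u$ with $u\cdot t<0$ and $u\cdot s<0$. Come in from infinity along the direction $-u$ to a point of $X$ which maximizes $u\cdot x$. On this path $W=0$, and we get a window. If $\sigma-\tau<\pi$ and the triad is not tight, start at a point where $W\ne0$ and go to infinity avoiding $Z$, as Lemma \ref{lm:holes} allows. This path must meet $X$. On the resulting candidate $\theta_\bs\ne\theta_\bt$, so it is a window by Lemma \ref{lm:order}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:plane}]
A lattice tile is a tile, and it is spectral by \cite{Fu}. Suppose, for a contradiction, that $\Omega$ tiles or is spectral but does not tile with a lattice. By Proposition \ref{prop:line}, our standing assumption holds. By Lemmas \ref{lm:tight} and \ref{lm:window}, for every compatible pair $t,s\in C$, one of $(t,s)$ and $(-t,-s)$ has a window. By compactness, finitely many open sets $O_1,\dots,O_k\subset X_\delta\setminus X$ provide such a window for every pair. We take $k\ge1$, and each $\overline{O_j}$ meets $X$.

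Let $C_\varepsilon$ be the set of $t\in T\setminus\{0\}$ for which $X+t$ meets $X_\varepsilon$. These sets decrease to $C$ as $\varepsilon\to0$. Each has measure at least $1$, because it contains $T\cap(y-\Omega)$ for $y\in X_\varepsilon\setminus X$. Hence $\gamma(C)\ge1$. Fix $\varepsilon$ with $\gamma(C_\varepsilon\setminus C)<1/(2k)$. Choose $y_j\in O_j\cap X_\varepsilon$ with $\gamma(y_j-\Omega)=1$ and $\gamma(y_j-\partial\Omega)=0$; almost every point satisfies both conditions. Then
\begin{equation}\label{eq:weight}
\gamma\{t\in C:y_j\in\Omega+t\}>1-\frac1{2k}\qquad(1\le j\le k).
\end{equation}

Discard the null set of $t\in C$ for which some $y_j$ lies in $\partial\Omega\pm t$. Write $-\bt=(-t,\tau+\pi)$, fix values $b_j$ of $\arg(-y_j)$, and define the integers
\[
n^\pm(\bt)=\frac1{2\pi}\sum_{j=1}^k\bigl(\theta^\pm_\bt(y_j)+\theta^\pm_{-\bt}(y_j)-2b_j\bigr).
\]
They are Borel functions of $\bt$, and they increase by $2k$ when $\tau$ increases by $2\pi$. By \eqref{eq:jump},
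\[
n^+(\bt)-n^-(\bt)=m(t)+m(-t),\qquad m(t):=|\{j:y_j\in\Omega+t\}|.
\]
This difference is at most $k$, since $2t$ is free by Lemma \ref{lm:cross}(ii). Therefore
\[
J_t=\{n^-(\bt),n^-(\bt)+1,\dots,n^+(\bt)\}\bmod 2k
\]
is an arc of $\ZZ/2k\ZZ$ which depends only on $t$ and has $m(t)+m(-t)+1$ elements.

Let $t,s\in C$ be compatible. Apply Lemma \ref{lm:order} to $(t,s)$ and to $(-t,-s)$ at each $y_j$. The window makes at least one of these inequalities strict, so $n^+(\bt)<n^-(\bs)$. The pair $(s,t)$ gives $n^+(\bs)<n^-(\bt)+2k$ in the same way. Thus $J_t$ and $J_s$ are disjoint. By Theorem \ref{thm:measure}(iii), for each residue $i$ the set $\{t\in C:i\in J_t\}$ has measure at most $1$. Summing over $i$, and using \eqref{eq:weight} and the evenness of $\gamma$, we obtain
\[
2k\ \ge\ \int_C|J_t|\,d\gamma(t)=2\int_Cm\,d\gamma+\gamma(C)\ >\ 2k\Bigl(1-\frac1{2k}\Bigr)+1=2k.
\]
This contradiction completes the proof.
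\end{proof}

\section{Discussion and open problems}

\subsection{The hypotheses in the plane}
By \cite{Zh}, connectedness cannot be dropped from Theorem \ref{main:plane}. We do not know whether boundedness can. It enters through the compactness of $C$ and through the use of extreme points of $\Omega$.

\begin{question}
Does Theorem \ref{main:plane} hold for unbounded connected open sets of finite measure?
\end{question}

Our proof also uses open, connected sets in an essential way. It says nothing about closed planar sets whose interior components touch only at boundary points.

\subsection{Weak tilings}
For convex bodies, the weak tiling property in Theorem \ref{thm:measure}(i) is the bridge from spectrality to tiling \cite{LM}. In the plane we needed the other three properties as well.

\begin{question}
Let $\Omega\subset\RR^2$ be a domain such that $\one_\Omega*\nu=1$ almost everywhere for some positive measure $\nu$ with $\nu(\{0\})=1$. Must $\Omega$ tile?
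\end{question}

\subsection{Between balls and convex bodies}
Theorems \ref{main:aperiodic} and \ref{main:balls} show that, for $d\ge3$, no condition on the homeomorphism type of a set which is satisfied by a ball can restore either conjecture. Any intermediate hypothesis must therefore be geometric. The sets of Section \ref{sec:balls} are long and winding, which suggests the following test case.

\begin{question}
Do Conjectures \ref{ptc} and \ref{fug} hold for star-shaped domains?
\end{question}

\end{document}
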